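\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Nu}{\operatorname{Nu}}

\begin{document}

\title[Front Speed Enhancement by Buoyancy]{Reaction-Diffusion Front Speed Enhancement\\ by the Rayleigh--Taylor Instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study flames that stir themselves through buoyancy as they rise in a vertical channel, in two and three dimensions. The model couples a reaction-advection-diffusion equation to the Stokes equations. It has flat fronts with the laminar speed at every Rayleigh number $\rho$, and these have been the obstacle to proving that gravity accelerates burning. We show that the obstacle disappears when a random force acts on the fluid, even one of size $\exp(-\rho^{1/50})$. For every combustion-type reaction and every front-like initial datum, the burning rate is then almost surely at least a constant times $\rho^{1/20}$. We prove the same lower bound for the Nusselt number in infinite Prandtl number Rayleigh--B\'enard convection.
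\end{abstract}

\maketitle

\section{Introduction and the Main Results}

A flame travels faster in a moving fluid than in a still one. Much is known about this effect when the flow is prescribed (see, e.g., \cite{ABP,CKOR,KR,NR,RZ}). In particular, Zlato\v s \cite{Z} proved that in a two-dimensional periodic flow the front speed of any combustion-type reaction is comparable to the square root of the effective diffusivity. Cellular flows of amplitude $A$ therefore produce speeds of order $A^{1/4}$.

Often, however, it is the flame that creates the flow. Burned gas is lighter than fresh gas, so a flame rising against gravity undergoes the Rayleigh--Taylor instability. The resulting convection is believed to set the rate of burning, for instance in type Ia supernovae, and it has been simulated extensively \cite{Hi,Kh,VR}. Our goal is to prove that the instability does accelerate the flame, by a factor that grows like a power of the strength of gravity.

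We consider the reactive Boussinesq system at infinite Prandtl number,
\begin{gather}
T_t+u\cdot\nabla T=\Delta T+f(T),\label{1.1}\\
-\Delta u+\nabla p=\rho Te_1+F,\qquad \nabla\cdot u=0,\label{1.2}
\end{gather}
for the temperature $T\in[0,1]$ and the velocity $u$. The domain is the {\it channel} $\Om=\R\times\omega$, where $d\in\{2,3\}$ and $\omega\subseteq\R^{d-1}$ is smooth, bounded and connected, with $|\omega|=1$. We write points as $(x,y)$, so that $x$ is the height and $e_1$ points up. The walls are insulating and no-slip ($\partial_nT=0$ and $u=0$ on $\partial\Om$), and there is no net flux ($\int_\omega u_1\,dy=0$). The parameter $\rho>0$ is the {\it Rayleigh number}, and $F$ is a small force described below.

The reaction $f\not\equiv0$ is any non-negative Lipschitz function on $[0,1]$ with $f(0)=f(1)=0$. This includes ignition, positive, and KPP reactions. Initial data are {\it front-like}: $T_0\in[0,1]$, with $T_0=1$ for $x\le-x_0$ and $T_0=0$ for $x\ge x_0$. Following \cite{CKOR}, we measure the speed of the flame by the {\it bulk burning rate} and its long time average,
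\[
V(t)\equiv\int_\Om f(T(t,\cdot)),\qquad \underline V\equiv\liminf_{t\to\infty}\frac1t\int_0^tV(s)\,ds .
\]
For a traveling front, $\underline V$ is its speed.

The unforced system and its Navier--Stokes version have been studied by several authors. Constantin, Kiselev, and Ryzhik \cite{CKR} proved upper bounds on the burning rate in a vertical strip, and showed that flat fronts are linearly unstable for large $\rho$. Curved fronts were obtained by bifurcation in \cite{TV}, and in slanted channels in \cite{BCR,CLR,L,LM}. Further upper bounds are in \cite{BCR,LR}, and speed-up was proved for a one-dimensional Burgers-type model in \cite{CRRV}. We know of no lower bound for the vertical channel that grows with $\rho$. Berestycki, Constantin, and Ryzhik \cite{BCR} point out the difficulty. If $F=0$ and $T_0$ is independent of $y$, then $u\equiv0$ and the flame does not feel gravity at all. So no estimate valid for all solutions can detect the speed-up.

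One expects that such slow solutions are never observed, because the slightest disturbance destroys them. We model the disturbance by a random force. Fix a non-decreasing $\sigma\in C^\infty(\R)$ with $\sigma=0$ on $(-\infty,0]$ and $\sigma=1$ on $[1,\infty)$, and let $\varphi(x)\equiv\sigma(x+1)-\sigma(x)$. Fix also $\eta\in C_c^\infty(\omega;\R^{d-1})$ with $\nabla_y\cdot\eta\not\equiv0$. For $j\in\Z$, the field
\begin{equation}\label{1.3}
\Phi_j(x,y)\equiv\big(\varphi(x-j)\,\nabla_y\cdot\eta(y),\,-\varphi'(x-j)\,\eta(y)\big)
\end{equation}
is an incompressible eddy at height $j$. Let $\xi_{n,j}$ be independent random variables with a common density, which has bounded variation and is supported in $[-1,1]$. We take
\begin{equation}\label{1.4}
F\equiv-\Delta v,\qquad v(t,\cdot)\equiv\eps\sum_{j\in\Z}\xi_{n,j}\Phi_j\quad\text{for } t\in\Big[\frac n\rho,\frac{n+1}\rho\Big),\ n=0,1,\dots.
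\end{equation}
Thus $|F|\le C\eps$, and $v$ is the flow that $F$ would produce without buoyancy. Our main result is the following.

\begin{theorem}\label{T1}
There are $c,\rho_0>0$, depending only on $\omega,f,\sigma,\eta$ and the law of $\xi_{n,j}$, with the following property. If
\begin{equation}\label{1.5}
\rho\ge\rho_0\qquad\text{and}\qquad \exp(-\rho^{1/50})\le\eps\le1,
\end{equation}
then for any front-like $T_0$, the solution of \eqref{1.1}, \eqref{1.2}, \eqref{1.4} satisfies
\[
\underline V\ge c\,\rho^{1/20}\qquad\text{almost surely.}
\]
\end{theorem}

{\it Remarks.} 1. The bound is independent of $\eps$, which may be smaller than any power of $\rho^{-1}$. The force does not do the work. Indeed, we always have $\underline V\le\|u\|_\infty+C$ by \eqref{4.1} below, so $\underline V\le C$ if the buoyancy term is deleted. As noted above, the theorem is false for $\eps=0$.
\smallskip

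2. Since $\|u\|_\infty\le C\rho$, we also have $\underline V\le C\rho$. We do not determine the correct exponent, and we do not expect it to be $\frac1{20}$. A flame of height $h$ should generate an eddy diffusivity of at least $\rho/h$, and the square root law of \cite{Z} then suggests $\underline V\sim h\gtrsim\rho^{1/3}$. Finite Prandtl numbers, and typical initial data for $\eps=0$, also remain open.
\smallskip

3. One may add to $v$ any incompressible field that is independent of the $\xi_{n,j}$, vanishes on $\partial\Om$, has no net flux, and is bounded by 1 in $W^{1,\infty}$. After conditioning on this field, the proof is unchanged.
\smallskip

The same obstacle is familiar from Rayleigh--B\'enard convection. Here $f\equiv0$, the domain is the {\it layer} $\Om=(0,1)\times\omega$ with $\omega=\R^{d-1}/\Z^{d-1}$, and
\begin{equation}\label{1.6}
T=1\text{ at }x=0,\qquad T=0\text{ at }x=1,\qquad u=0\text{ at }x=0,1.
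\end{equation}
Heat transport is measured by the {\it Nusselt number}
\[
\Nu\equiv1+\liminf_{t\to\infty}\frac1t\int_0^t\!\!\int_\Om u_1T .
\]
For $F=0$ it is at most $C\rho^{1/3}$, up to logarithmic factors \cite{DOR,OS}. Malkus \cite{M} and Howard \cite{Ho} argued that $\Nu\sim\rho^{1/3}$, because a smaller heat flux would leave the boundary layers unstable. But the conducting state $T=1-x$ has $\Nu=1$ for all $\rho$. Lower bounds have been derived under the assumption of marginal stability \cite{WDCK}, and F\"oldes and Park \cite{FP} have recently proved one for a stochastically forced system. The use of noise for this purpose is therefore not new here. The point of our next result is that the bound is uniform down to exponentially small noise.

In the layer we use \eqref{1.4} with eddies that accumulate at the two plates. For $j\in\Z$ let
\[
\varphi_j(x)\equiv\sin\Big(\frac\pi2\,\varphi\Big(\log_2\frac x{1-x}-j\Big)\Big),
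\]
let $m_j\equiv2^{j+1}$ for $j\ge0$ and $m_j\equiv2^{|j|+1}+1$ for $j<0$, and replace \eqref{1.3} by
\begin{equation}\label{1.7}
\Phi_j\equiv4^{-|j|}\Big(\varphi_j(x)\cos(2\pi m_jy_1),\,-\frac{\varphi_j'(x)}{2\pi m_j}\sin(2\pi m_jy_1),\,0\Big).
\end{equation}
The last component is omitted if $d=2$. Again $|F|\le C\eps$.

\begin{theorem}\label{T2}
There are $c,\rho_0>0$, depending only on $\sigma$ and the law of $\xi_{n,j}$, such that if \eqref{1.5} holds, then for any $T_0\in[0,1]$ the solution of \eqref{1.1}, \eqref{1.2}, \eqref{1.4} in the layer satisfies
\[
\Nu\ge c\,\rho^{1/20}\qquad\text{almost surely.}
\]
\end{theorem}

Both results come from a rigorous version of the stability argument of Malkus and Howard. A solution that transports little heat must be close to hydrostatic balance, with hot fluid below cold fluid somewhere. This configuration is violently unstable, and small noise is known to eject trajectories from an unstable equilibrium in logarithmic time \cite{Ki}. The trouble is that the solution need not be near any equilibrium at the scale of the noise. It may contain small-scale convection which is far stronger than the noise, and which could conceivably cancel it.

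We therefore never compare the solution with an equilibrium. We compare two solutions whose forces differ by a tiny fixed field. The two are almost equally likely, and we show in Theorem \ref{T3} that they cannot both be slow, even for a short time. So in each short time step the solution is fast with probability at least $\frac13$, whatever its past.

The paper is organized as follows. Section \ref{S2} collects estimates on the Stokes equations. In Section \ref{S3} we prove Theorem \ref{T3}, for the channel and the layer at once. Theorem \ref{T1} is proved in Section \ref{S4} and Theorem \ref{T2} in Section \ref{S5}.

\section{Nearly Hydrostatic Stokes Flows}\label{S2}

In this section and the next, $\Om$ is either the channel or the layer. The constants $C,c>0$ depend only on the quantities listed in Theorem \ref{T1}. We write $\|\cdot\|_p$ for the norm of $L^p(\Om)$, let $\bar g(x)\equiv\int_\omega g(x,y)\,dy$, and let $\Om_J\equiv\{(x,y)\in\Om\,|\,x\in J\}$.

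Let $\cV$ be the space of incompressible fields in $H^1_0(\Om)$, with
\[
\langle w,\zeta\rangle\equiv\int_\Om\nabla w:\nabla\zeta,\qquad\|w\|\equiv\|\nabla w\|_2 .
\]
For $g\in L^2(\Om)$, or $g\in H^{-1}(\Om)$, define $Sg\in\cV$ by
\begin{equation}\label{2.1}
\langle Sg,\zeta\rangle=\int_\Om g\,\zeta_1\qquad\text{for all }\zeta\in\cV .
\end{equation}
Each $\zeta\in\cV$ has $\bar\zeta_1\equiv0$, so functions of $x$ alone produce no flow. In the channel we always have $T-1_{x<0}\in L^2(\Om)$, and we write $ST$ for $S(T-1_{x<0})$. Then \eqref{1.2} with $F=-\Delta v$ reads
\begin{equation}\label{2.2}
u=\rho w+v,\qquad w\equiv ST .
\end{equation}

We use two classical facts from \cite{G}. First, there is a bounded linear operator $B$ from the mean-zero functions in $L^2(\omega)$ to $H^1_0(\omega;\R^{d-1})$ with $\nabla_y\cdot Bh=h$. (In the layer, $B=\nabla_y\Delta_y^{-1}$.) Second, for $2\le p<\infty$ and $a\in\R$,
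\begin{equation}\label{2.3}
\|Sg\|_{W^{2,p}(\Om_{[a-1,a+1]})}\le C_p\big(\|g\|_{L^p(\Om_{[a-2,a+2]})}+\|\nabla Sg\|_{L^2(\Om_{[a-2,a+2]})}\big).
\end{equation}

Our first lemma is a standard estimate of Saint-Venant type.

\begin{lemma}\label{L1}
Let $g\in L^2(\Om)$ and $w=Sg$.

(i) We have $\|w\|_{H^2}\le C\|g\|_2$ and $\|w\|_{W^{1,\infty}}\le C\|g\|_\infty$.

(ii) In the channel there is $\lambda>0$ such that for any bounded positive $\phi\in C^2(\R)$ with $|\phi'|+|\phi''|\le\lambda\phi$,
\[
\int_\Om\phi|\nabla w|^2\le2\int_\Om\phi\,g\,w_1\qquad\text{and}\qquad
\|\phi^{1/2}w\|_2+\|\phi^{1/2}w\|_\infty\le C\|\phi^{1/2}g\|_2 .
\]
\end{lemma}

\begin{proof}
In the channel, use \eqref{2.1} with $\zeta=\phi w-(0,\phi'Bw_1)$, where $B$ acts on each cross-section. This field is in $\cV$ and has $\zeta_1=\phi w_1$. The Poincar\'e inequality on $\omega$ then gives
\[
\int_\Om\phi|\nabla w|^2\le\int_\Om\phi\,g\,w_1+C\lambda\int_\Om\phi|\nabla w|^2 ,
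\]
which is the first claim in (ii) when $\lambda$ is small. It follows that $\int\phi|\nabla w|^2\le C\int\phi g^2$. Summing \eqref{2.3} with $p=2$ over $a\in\Z$, with weights $\phi(a)$, yields the second claim and also the $H^2$ bound. The $W^{1,\infty}$ bound follows from \eqref{2.3} with $p=4$ and the choice $\phi(x)=1/\cosh(c(x-a))$. In the layer, (i) is immediate from \eqref{2.1} and \eqref{2.3}.
\end{proof}

We call $v$ {\it admissible} if it is measurable in time and incompressible, vanishes on $\partial\Om$, has $\bar v_1\equiv0$, and satisfies $\|v(t)\|_{W^{1,\infty}}\le M$. Here $M$ is a constant so large that \eqref{1.4} is admissible whenever $\eps\le1$ and $|\xi_{n,j}|\le2$. For admissible $v$, Lemma \ref{L1}, the maximum principle, and the usual fixed point argument give a unique global solution of \eqref{1.1}, \eqref{2.2}. It depends measurably on $v$, and for $\rho\ge1$ it satisfies
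\begin{equation}\label{2.4}
0\le T\le1,\qquad\|u(t)\|_{W^{1,\infty}}\le C\rho,\qquad N(t)\equiv\|\nabla T(t)\|_2^2\in L^1_{\rm loc}[0,\infty).
\end{equation}

The next lemma says that a temperature which generates little flow is nearly a function of height. Hydrostatic balance at large $\rho$ was exploited in a related way in \cite{CNR}.

\begin{lemma}\label{L2}
Let $T$ be as above at a time when $\nabla T\in L^2(\Om)$, and let $w=ST$. Let $J=[a-A,a+A]$ and $J'=[a-A-1,a+A+1]$. For all small $r>0$,
\[
\|T-\bar T\|_{L^2(\Om_J)}^2\le Cr^{-1}\|\nabla w\|_{L^2(\Om_{J'})}\|\nabla T\|_2+Cr^2\|\nabla T\|_2^2 .
\]
In the layer we assume $J\supseteq[0,1]$.
\end{lemma}

\begin{proof}
Let $\chi(x)\in[0,1]$ be a cutoff that equals 1 on $J$, vanishes outside $J'$, and has $\|\chi\|_{C^2}\le C$. Put $g\equiv\chi(T-\bar T)$, so that $\|g\|_{H^1}\le C\|\nabla T\|_2$. We claim that there is $h\in H^1_0(\Om)$ with $\bar h\equiv0$ and
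\begin{equation}\label{2.5}
\|g-h\|_2\le\tfrac12\|g\|_2+Cr\|\nabla T\|_2,\qquad\|h\|_{H^1}+\|h_{xx}\|_2\le Cr^{-1}\|\nabla T\|_2 .
\end{equation}

In the channel, let $g^r$ be the mollification of $g$ in $x$ at scale $r$. Let $\chi_r\in C_c^\infty(\omega;[0,1])$ equal 1 outside the $r$-neighborhood of $\partial\omega$, with $|\nabla\chi_r|\le C/r$. Take $h\equiv\chi_r(y)(g^r-k(x))$, with $k(x)$ chosen so that $\bar h\equiv0$. We have $\|g-g^r\|_2\le Cr\|\nabla T\|_2$. Since $g^r$ has mean zero on each cross-section, the trace inequality gives
\[
\|g^r-h\|_2^2\le C\|(1-\chi_r)g^r\|_2^2\le Cr\|g\|_2\|g\|_{H^1}.
\]
Now \eqref{2.5} follows. In the layer, $g$ vanishes on the plates. We cut it off within distance $2r$ of them and mollify in $x$ at scale $r$, and \eqref{2.5} follows from the Hardy inequality.

The field $\zeta\equiv(\chi h,-\partial_x(\chi Bh))$ belongs to $\cV$, vanishes outside $\Om_{J'}$, and has $\|\zeta\|\le Cr^{-1}\|\nabla T\|_2$. By \eqref{2.1} we have $\int gh=\langle w,\zeta\rangle$. Hence
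\[
\|g\|_2^2\le Cr^{-1}\|\nabla w\|_{L^2(\Om_{J'})}\|\nabla T\|_2+\|g\|_2\|g-h\|_2,
\]
and \eqref{2.5} completes the proof.
\end{proof}

\section{Short Time Instability of Slow Solutions}\label{S3}

From now on $\rho$ is large, and
\begin{equation}\label{3.1}
\ell\equiv\rho^{1/20},\qquad R\equiv\ell^3,\qquad\tau\equiv\frac{\lceil\ell^{3/2}\rceil}\rho .
\end{equation}
Here $\ell$ is the speed we aim for, $\tau$ is the time step, and $R$ exceeds the distance over which perturbations spread in one step. Fix a height $a\in\R$, with $a=0$ in the layer, and let $W_k\equiv\Om_{[a-kR,a+kR]}$. In the layer all the $W_k$ equal $\Om$. We write $[g]\equiv\tau^{-1}\int_0^\tau g\,dt$ for time averages.

We call a solution on $[0,\tau]$ {\it quiet at $a$} if
\begin{equation}\label{3.2}
[V+N]\le\ell\qquad\text{and}\qquad\big[\|\nabla w\|_{L^2(W_4)}^2\big]\le\frac{R\ell}\rho .
\end{equation}
Its {\it mean profile} is $b(x)\equiv[\bar T](x)$. The main result of this section is that an unstable mean profile prevents two nearby solutions from both being quiet.

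\begin{theorem}\label{T3}
For each $c_0>0$ the following holds when $\rho$ is large enough. Let $T$ and $\tilde T$ be solutions with the same initial datum, corresponding to admissible fields $v$ and $\tilde v=v+\psi$. Assume that $\psi\in\cV$ is independent of time, vanishes outside $W_2$, and satisfies
\begin{equation}\label{3.3}
\exp(-2\ell^{2/5})\le\|\psi\|\le1,\qquad\|\psi\|_{H^2}\le\ell^2\|\psi\| .
\end{equation}
If $T$ is quiet at $a$ and its mean profile satisfies
\begin{equation}\label{3.4}
-\int_\Om b'\psi_1^2\ge\frac{c_0}\ell\|\psi\|^2,
\end{equation}
then $\tilde T$ is not quiet at $a$.
\end{theorem}

We first record what being quiet implies.

\begin{lemma}\label{L3}
Let $T$ be quiet at $a$. Then
\begin{gather}
\big[\|u\|_{L^\infty(W_3)}^2\big]\le C\rho^{4/3}\ell^{8/3},\label{3.5}\\
\big[\|T-b\|_{L^2(W_3)}^2\big]\le C\ell^{-9/2}.\label{3.6}
\end{gather}
Moreover, for $s,t\in[0,\tau]$ and $\chi\in H^1_0(a-4R,a+4R)$ (in the layer, $\chi\in H^1_0(0,1)$),
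\begin{equation}\label{3.7}
\Big|\int\chi(x)\big(\bar T(t,x)-\bar T(s,x)\big)dx\Big|\le C\ell^{-13/2}\|\chi\|_{H^1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{2.2}, \eqref{3.2} and the Poincar\'e inequality,
\begin{equation}\label{3.8}
\big[\|u\|_{H^1(W_4)}^2\big]\le C\rho\ell^4 .
\end{equation}
If $|u|=h$ at a point of $W_3$, then \eqref{2.4} shows that $|u|\ge h/2$ on a subset of $W_4$ of measure at least $c(h/\rho)^3$. Hence
\[
\|u\|_{L^\infty(W_3)}\le C\rho^{1/3}\|u\|_{L^6(W_4)}^{2/3}\le C\rho^{1/3}\|u\|_{H^1(W_4)}^{2/3},
\]
and \eqref{3.5} follows from \eqref{3.8} and Jensen's inequality.

Next, \eqref{1.1} gives
\[
\frac d{dt}\int_\Om\chi T=\int_\Om\chi'(u_1T-T_x)+\int_\Om\chi f(T).
\]
Since $\|f(T)\|_2^2\le CV$, the left side of \eqref{3.7} is at most $C\tau\rho^{1/2}\ell^2\|\chi\|_{H^1}$. This proves \eqref{3.7}.

Lemma \ref{L2} with $r=\ell^{-3}$ and \eqref{3.2} yield
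\[
\big[\|T-\bar T\|_{L^2(W_3)}^2\big]\le C\ell^3(\ell^4/\rho)^{1/2}\ell^{1/2}+C\ell^{-5}\le C\ell^{-9/2}.
\]
Finally, fix $t$ and use \eqref{3.7} with $\chi=\chi_0\,(\bar T(t)-b)$. Here $\chi_0\in[0,1]$ is a 1-Lipschitz cutoff that equals 1 on $W_3$ and vanishes outside $W_4$. (In the layer $\chi_0\equiv1$, and $\bar T(t)-b$ vanishes on the plates.) Averaging in $s$, and using $\|b'\|_{L^2}^2\le[N]\le\ell$, we get
\[
\|\bar T(t)-b\|_{L^2(W_3)}^2\le C\ell^{-13/2}\big(R^{1/2}+N(t)^{1/2}\big).
\]
The time average of the right side is at most $C\ell^{-5}$, and \eqref{3.6} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose that both solutions are quiet at $a$. Let
\[
\delta\equiv\|\psi\|,\qquad G\equiv\rho(\tilde T-T),\qquad U\equiv\tilde u-u=SG+\psi,\qquad\nu(t)\equiv\|U(t)\| .
\]
Then $G(0)=0$ and $U(0)=\psi$. The function $G$ satisfies homogeneous boundary conditions and
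\begin{equation}\label{3.9}
G_t+\tilde u\cdot\nabla G+\rho\,U\cdot\nabla T=\Delta G+\kappa G,\qquad|\kappa|\le C .
\end{equation}
With $N=\|\nabla T\|_2^2$, we have from \eqref{3.1} and \eqref{3.2} that
\begin{equation}\label{3.10}
\rho\int_0^\tau\big(1+N^{1/2}\big)dt\le C\ell^2 .
\end{equation}
We will show that $\nu$ grows exponentially and reaches an impossible size.

\smallskip
{\it Step 1: The difference is negligible outside $W_3$.} We claim that on $[0,\tau]$,
\begin{equation}\label{3.11}
\|G\|_{L^2(\Om\setminus W_3)}+\|U\|_{L^2(\Om\setminus W_3)}\le\frac\delta\rho .
\end{equation}
Only the channel needs a proof. Let $\phi(x)\equiv\exp\big(cR\,\sigma(|x-a|/R-2)\big)$, with $c$ so small that Lemma \ref{L1}(ii) applies. Then $\phi=1$ on $W_2$ and $\phi=e^{cR}$ outside $W_3$. If $Y^2\equiv\int\phi G^2+\|\psi\|_{H^2}^2$, the lemma gives
\[
\|\phi^{1/2}U\|_2+\|\phi^{1/2}U\|_\infty\le CY .
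\]
Multiplying \eqref{3.9} by $\phi G$ and using \eqref{2.4}, we obtain
\[
\tfrac12(Y^2)'\le\int_\Om\Big(\frac{\phi'\tilde u_1+\phi''}2+\kappa\phi\Big)G^2-\rho\int_\Om\phi\,G\,U\cdot\nabla T\le C\rho\big(1+N^{1/2}\big)Y^2 .
\]
So $Y\le\ell^2\delta e^{C\ell^2}$ by \eqref{3.3} and \eqref{3.10}. The left side of \eqref{3.11} is at most $Ce^{-cR/2}Y$, and $R=\ell^3$, so the claim follows.

\smallskip
{\it Step 2: Stronger norms are controlled by $\nu$.} Let $Z^2\equiv\|G\|_2^2+\|\psi\|_{H^2}^2$. Lemma \ref{L1}(i) gives $\|U\|_{H^2}\le CZ$. By Agmon's inequality, $\|U\|_\infty\le C\nu^{1/2}Z^{1/2}\le CZ$. Multiplying \eqref{3.9} by $G$ therefore gives
\begin{equation}\label{3.12}
ZZ'+\|\nabla G\|_2^2\le CZ^2+C\rho N^{1/2}\nu^{1/2}Z^{3/2}.
\end{equation}
Divide by $Z^2$ and integrate. Since $Z(\tau)\ge Z(0)$, we get from \eqref{3.10} that
\begin{equation}\label{3.13}
\int_0^\tau\frac{\|\nabla G\|_2^2}{Z^2}\,dt\le C\ell^2 .
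\end{equation}

Let $t_*\in(0,\tau]$ be the largest time such that
\begin{equation}\label{3.14}
\nu(s)\le2\nu(t)\qquad\text{whenever }0\le s\le t\le t_* .
\end{equation}
In particular, $\nu\ge\delta/2$ on $[0,t_*]$. By \eqref{3.12},
\[
(Z^{1/2})'\le CZ^{1/2}+C\rho N^{1/2}\nu^{1/2},
\]
and $Z(0)\le\ell^2\delta$. So \eqref{3.10} and \eqref{3.14} give
\begin{equation}\label{3.15}
Z\le C\ell^4\nu\qquad\text{on }[0,t_*].
\end{equation}

\smallskip
{\it Step 3: The difference almost solves a self-adjoint equation.} Define $\cL$ on $\cV$ by
\[
\langle\cL\zeta,\zeta^*\rangle\equiv\rho\int_\Om b\,\zeta\cdot\nabla\zeta_1^*=-\rho\int_\Om b'\zeta_1\zeta_1^* .
\]
This operator is bounded, self-adjoint, and independent of time. Since $U_t=SG_t$, equation \eqref{3.9} shows that $U_t=\cL U+\cE$, where
\[
\langle\cE,\zeta\rangle=\int_\Om\big(G\tilde u+\rho(T-b)U-\nabla G\big)\cdot\nabla\zeta_1+\int_\Om\kappa G\zeta_1 .
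\]
In particular, $U\in H^1(0,\tau;\cV)$. As $|T-b|\le1$, we have
\[
\|(T-b)U\|_{L^2(W_3)}\le\|T-b\|_{L^3(W_3)}\|U\|_6\le C\|T-b\|_{L^2(W_3)}^{2/3}\,\nu .
\]
Outside $W_3$ we use \eqref{2.4} and \eqref{3.11}. The result is
\[
\|\cE\|\le C\Big(\|\tilde u\|_{L^\infty(W_3)}Z+\rho\|T-b\|_{L^2(W_3)}^{2/3}\,\nu+\|\nabla G\|_2+Z+\delta\Big).
\]
Now apply \eqref{3.5} to $\tilde T$ and \eqref{3.6} to $T$. Together with \eqref{3.13}, \eqref{3.15} and $\rho=\ell^{20}$, they give
\[
\int_0^{t_*}\frac{\|\cE\|^2}{\nu^2}\,dt\le C\big(\ell^8\tau\rho^{4/3}\ell^{8/3}+\rho^2\tau\ell^{-3}+\ell^{10}\big)\le C\rho\,\ell^{-7/6}.
\]
Let $\Lambda\equiv c_0\rho/\ell$. For large $\rho$ we conclude that
\begin{equation}\label{3.16}
\int_0^{t_*}\frac{\|\cE\|^2}{\nu^2}\,dt\le\frac\Lambda2 .
\end{equation}

\smallskip
{\it Step 4: Growth.} We use the logarithmic convexity method of Agmon and Nirenberg \cite{AN}. Let $q\equiv\langle\cL U,U\rangle/\nu^2$, so that $q(0)\ge\Lambda$ by \eqref{3.4}. Since $(\cL-q)U$ is orthogonal to $U$, on $[0,t_*]$ we have
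\[
q'=\frac{2\langle U_t,(\cL-q)U\rangle}{\nu^2}=\frac{2\|(\cL-q)U\|^2+2\langle\cE,(\cL-q)U\rangle}{\nu^2}\ge-\frac{\|\cE\|^2}{2\nu^2}.
\]
Thus $q\ge\Lambda/2$ on $[0,t_*]$. We also have $(\log\nu)'\ge q-\|\cE\|/\nu$. So \eqref{3.16} gives, for $0\le s\le t\le t_*$,
\[
\log\frac{\nu(t)}{\nu(s)}\ge\frac{\Lambda(t-s)}2-\Big(\frac{\Lambda(t-s)}2\Big)^{1/2}\ge\frac{\Lambda(t-s)}4-\frac12 .
\]
Since $e^{1/2}<2$, this improves \eqref{3.14}, and hence $t_*=\tau$. Therefore
\[
\nu(\tau)\ge\exp\Big(\frac{c_0}4\ell^{1/2}-2\ell^{2/5}-\frac12\Big).
\]
On the other hand, $|G|\le\rho$ and \eqref{3.11} give $\nu\le C\|G\|_2+\delta\le C\rho R^{1/2}$. This is a contradiction for large $\rho$.
\end{proof}

We will use Theorem \ref{T3} in the following form.

\begin{corollary}\label{C1}
Let $c_0>0$, let $\rho$ be large, fix an initial datum, and let $v$ be given by \eqref{1.4} with $\eps\le1$. Let $\psi=\eps\sum_j\alpha_j\Phi_j$, with non-random $\alpha_j$ such that $\sum_j|\alpha_j|\le\ell^{-7/4}$. Assume that $\psi$ vanishes outside $W_2$ and satisfies \eqref{3.3}, and that \eqref{3.4} holds whenever the solution is quiet at $a$. Then the solution is quiet at $a$ with probability at most $\frac23$.
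\end{corollary}

\begin{proof}
Let $\xi$ be the family of the $\xi_{n,j}$ with $0\le n<\rho\tau$. Let $\tilde\xi_{n,j}\equiv\xi_{n,j}+\alpha_j$, which corresponds to $\tilde v=v+\psi$. The common density has bounded variation, so the total variation distance between the laws of $\xi$ and $\tilde\xi$ is at most
\[
C\rho\tau\sum_j|\alpha_j|\le C\ell^{-1/4}\le\tfrac13 .
\]
Let $Q$ be the set of values of the noise for which the solution is quiet at $a$. By Theorem \ref{T3}, $\xi\in Q$ implies $\tilde\xi\notin Q$. Hence
\[
\mathbb P(\xi\in Q)\le\mathbb P(\tilde\xi\notin Q)\le1-\mathbb P(\xi\in Q)+\tfrac13 .\qedhere
\]
\end{proof}

\section{Burning Rate in Vertical Channels}\label{S4}

We now prove Theorem \ref{T1}. Let $m(t)\equiv\int_0^tV$. Comparison with exponential supersolutions of \eqref{1.1} gives
\begin{equation}\label{4.1}
T\le e^{x_0-x+c_*t},\qquad1-T\le e^{x_0+x+c_*t},\qquad c_*\equiv\|u\|_\infty+1+\|f'\|_\infty .
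\end{equation}
This justifies the integrations by parts below. In particular, $\int_\Om(T-1_{x<0})-m(t)$ is constant in time. We first show that $m$ controls the other quantities we need. Constants implicit in $O(\cdot)$ may depend on $\rho$ and $x_0$.

\begin{lemma}\label{L4}
As $t\to\infty$,
\[
\int_{\Om_{(0,\infty)}}T(t)\le m(t)+O(\sqrt t)\qquad\text{and}\qquad\int_0^tN\le m(t)+O(\sqrt t).
\]
\end{lemma}

\begin{proof}
Let $P\equiv1-T$ and $\alpha\in(0,1]$. Since $\bar u_1\equiv0$, on each cross-section we have
\[
\Big|\int_\omega u_1P^2\Big|=\Big|\int_\omega u_1(P^2-\bar P^2)\Big|\le C\rho\|\nabla_yP\|_{L^2(\omega)}\|P\|_{L^2(\omega)} .
\]
Using also $f\ge0$, we get
\[
\frac d{dt}\int_\Om e^{-\alpha x}P^2\le\int_\Om e^{-\alpha x}\big(-\alpha u_1P^2+\alpha^2P^2-2|\nabla P|^2\big)\le C\rho^2\alpha^2\int_\Om e^{-\alpha x}P^2 .
\]
Given $t\ge1$, take $\alpha=t^{-1/2}$. Then $\int e^{-\alpha x}P(t)^2=O(\sqrt t)$, and the Schwarz inequality yields $\int_{\Om_{(-\infty,0)}}P(t)=O(\sqrt t)$. This proves the first claim, and also shows that $\int_\Om T(1-T)\le m(t)+O(\sqrt t)$. The second claim now follows from
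\[
\frac d{dt}\int_\Om T(1-T)=2N+\int_\Om(1-2T)f(T)\ge2N-V .\qedhere
\]
\end{proof}

The solution need not be monotone in $x$, and it may have several fronts at once. To locate them, fix $\mu\in(0,1)$ and $\gamma>0$ such that $f>0$ on $[\mu-2\gamma,\mu+2\gamma]$. Let $\beta>0$ be a small constant, to be chosen below, and define
\[
\phi(x)\equiv\frac1{\pi\beta R\cosh(x/\beta R)},\qquad\Psi(x)\equiv\int_{-\infty}^x\phi,\qquad
H(t,a)\equiv\mu a+\int_\Om\Psi(x-a)\,T(t,x,y).
\]
The derivative $H_a$ is $\mu$ minus a local average of $T$. So $H(t,\cdot)$ has its local minima where this average falls through $\mu$.

Convection carries heat upward, and therefore increases $H$. Indeed, \eqref{1.1}, \eqref{2.2} and Lemma \ref{L1}(ii) give
\begin{equation}\label{4.2}
H_t(t,a)\ge\int_\Om\phi(x-a)\,u_1T+\int_\Om\phi'(x-a)\,T\ge\frac{c\rho}R\|\nabla w\|_{L^2(W_4)}^2-C_1,
\end{equation}
where $W_4$ is centered at $a$ and $C_1$ is independent of $\rho$.

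Call $a$ {\it good at time $t$} if
\begin{equation}\label{4.3}
H(t,a\pm R)\ge H(t,a)-2\qquad\text{for both signs.}
\end{equation}

\begin{lemma}\label{L5}
Let $t_0$ be a multiple of $\tau$, and condition on the noise before time $t_0$. If $a$ is good at time $t_0$, then $T(t_0+\cdot)$ is quiet at $a$ with probability at most $\frac23$.
\end{lemma}

\begin{proof}
The noise after $t_0$ is independent of the past, so we may shift time and let $t_0=0$. Let $k\equiv\phi*1_{[a,a+R]}$. Then
\[
H(t,a+R)-H(t,a)=\mu R-\int k\bar T\,dx,\qquad\|k-1_{[a,a+R]}\|_{L^1}\le C\beta R .
\]
By \eqref{1.1} and \eqref{2.4}, the integral $\int k\bar T\,dx$ changes by at most $C\rho\tau\le C\ell^{3/2}$ during $[0,\tau]$. This is small compared to $R$. The same holds for $[a-R,a]$. So if $\beta$ is small and $\rho$ is large, \eqref{4.3} implies
\begin{equation}\label{4.4}
\frac1R\int_{a-R}^a\bar T\,dx\ge\mu-\frac\gamma2,\qquad\frac1R\int_a^{a+R}\bar T\,dx\le\mu+\frac\gamma2\qquad\text{for }t\in[0,\tau].
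\end{equation}

We next show that a quiet solution contains a narrow front, by adapting the proof of the width bound in \cite[Theorem 3.1]{Z}. Suppose that $T$ is quiet at $a$, and pick $t_1\in[0,\tau]$ with $V(t_1)+N(t_1)\le\ell$. Call a cell $\Om_{[j,j+1]}$, $j\in\Z$, {\it active} if the integral of $f(T)+|\nabla T|^2$ over it at time $t_1$ exceeds $c_1$. There are at most $\ell/c_1$ active cells.

On any other cell, let $T_j$ be the mean of $T(t_1)$. Then $|\bar T(t_1)-T_j|\le\sqrt{c_1}$ on $[j,j+1]$. The Poincar\'e inequality and Lipschitz continuity of $f$ give $f(T_j)\le c_1+C\sqrt{c_1}$. We fix $c_1\le\gamma^2$ so small that this forces $|T_j-\mu|>2\gamma$. Then the cell is either {\it hot}, with $\bar T(t_1)\ge\mu+\gamma$ on it, or {\it cold}, with $\bar T(t_1)\le\mu-\gamma$ on it.

Since $\ell/R\to0$, \eqref{4.4} shows that $\Om_{[a-R,a]}$ contains a hot cell and $\Om_{[a,a+R]}$ contains a cold one. So there is a hot cell $\Om_{[j_1-1,j_1]}$ and a cold cell $\Om_{[j_2,j_2+1]}$ with only active cells between them. In particular,
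\begin{equation}\label{4.5}
a-R\le j_1\le j_2\le a+R,\qquad j_2-j_1\le\ell/c_1 .
\end{equation}

For any pair of integers satisfying \eqref{4.5}, let
\[
\chi(x)\equiv\sum_{j=j_1}^{j_2}\varphi(x-j),\qquad D_{j_1,j_2}(t)\equiv\int\bar T(t,x)\,(\chi^2)'(x)\,dx .
\]
The function $(\chi^2)'$ is a probability density on $[j_1-1,j_1]$ minus a probability density on $[j_2,j_2+1]$. So the pair found above has $D_{j_1,j_2}(t_1)\ge2\gamma$. By \eqref{3.7}, each $D_{j_1,j_2}$ varies by at most $C\ell^{-13/2}$ on $[0,\tau]$ when $T$ is quiet at $a$.

Now choose the pair satisfying \eqref{4.5} that maximizes $D_{j_1,j_2}(0)$. This choice depends only on the initial datum. By what we have shown, it satisfies $[D_{j_1,j_2}]\ge\gamma$ whenever $T$ is quiet at $a$. Let
\[
\psi\equiv\eps\ell^{-3}\sum_{j=j_1}^{j_2}\Phi_j=\eps\ell^{-3}\big(\chi\,\nabla_y\cdot\eta,\,-\chi'\eta\big).
\]
Both $\|\psi\|^2$ and $\|\psi\|_{H^2}^2$ are comparable to $\eps^2\ell^{-6}(j_2-j_1+1)$. Since $\eps\ge\exp(-\ell^{2/5})$, we obtain \eqref{3.3}. When $T$ is quiet at $a$,
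\[
-\int_\Om b'\psi_1^2=\eps^2\ell^{-6}\,\|\nabla_y\cdot\eta\|_{L^2(\omega)}^2\,[D_{j_1,j_2}]\ge\frac c\ell\|\psi\|^2,
\]
which is \eqref{3.4}. Finally, $\psi$ vanishes outside $W_2$ and $\sum_j|\alpha_j|\le C\ell^{-2}$. So Corollary \ref{C1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let
\[
\Theta(t,a)\equiv H(t,a)+C_1t+\int_0^t(V+N),\qquad\cY(t)\equiv\int_\R e^{-\Theta(t,a)}\,da .
\]
We have $\cY(0)<\infty$ because $0<\mu<1$ and $T_0$ is front-like. By \eqref{4.2}, $\Theta$ is non-decreasing in $t$. By \eqref{3.2} and \eqref{4.2}, it increases by at least $c_2\ell\tau$ during any time step in which the solution is not quiet at $a$.

Let $\pi_t$ be the probability measure on $\R$ with density $e^{-\Theta(t,a)}/\cY(t)$. Translation invariance of the Lebesgue measure gives
\[
\int e^{H(t,a)-H(t,a\pm R)}\,d\pi_t(a)=1 .
\]
By the Markov inequality, the good points have $\pi_t$-measure at least $1-2e^{-2}>\frac12$.

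Let $t_0$ be a multiple of $\tau$. Lemma \ref{L5} and $\ell\tau\le1$ now show that, conditionally on the noise before $t_0$,
\[
\mathbb E\,\cY(t_0+\tau)\le\Big(1-\frac16\big(1-e^{-c_2\ell\tau}\big)\Big)\cY(t_0)\le e^{-2c_3\ell\tau}\cY(t_0)
\]
for some $c_3>0$. Hence $\mathbb E\,\cY(n\tau)\le e^{-2c_3\ell n\tau}\cY(0)$. By the Borel--Cantelli lemma, almost surely $\cY(n\tau)\le e^{-c_3\ell n\tau}$ for all large $n$. For these $n$,
\[
\max_{a\in[0,1]}\Theta(n\tau,a)\ge c_3\ell n\tau .
\]
On the other hand, Lemma \ref{L4} gives
\[
\max_{a\in[0,1]}\Theta(t,a)\le3m(t)+C_1t+O(\sqrt t).
\]
Since $m$ is non-decreasing, it follows that $3\underline V+C_1\ge c_3\ell$ almost surely. This proves the theorem for large $\rho$.
\end{proof}

\section{Heat Flux in Rayleigh--B\'enard Convection}\label{S5}

In the layer there is no front to locate, and one field $\psi$ works for all quiet solutions. It uses a different horizontal wavenumber at each distance from the plates, like Busse's multi-wavenumber fields \cite{Bu}.

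\begin{proof}[Proof of Theorem \ref{T2}]
Choose $K\in\mathbb N$ with $16\ell\le2^K<32\ell$, and let
\[
\psi\equiv\eps\ell^{-4}\sum_{|j|\le K}4^{|j|}\Phi_j .
\]
Then $\sum_j|\alpha_j|\le C\ell^{-2}$. The function $\varphi_j$ is supported in an interval of length comparable to $2^{-|j|}$, and its $i$-th derivative is at most $C_i2^{i|j|}$. The $m_j$ are distinct and comparable to $2^{|j|}$, so the $\Phi_j$ are orthogonal in $\cV$ and in $H^2(\Om)$. It follows that
\[
c\,\eps^2\ell^{-7}\le\|\psi\|^2\le C\eps^2\ell^{-7},\qquad\|\psi\|_{H^2}\le C\ell\|\psi\| ,
\]
which gives \eqref{3.3}.

Orthogonality also gives $\overline{\psi_1^2}=\frac12\eps^2\ell^{-8}\chi$, where $\chi\equiv\sum_{|j|\le K}\varphi_j^2$. Since $\sum_{j\in\Z}\varphi_j^2\equiv1$, the function $\chi$ increases from 0 to 1 on $[0,2^{-K}]$, decreases from 1 to 0 on $[1-2^{-K},1]$, and equals 1 in between.

If $T$ is quiet, then $b(0)=1$, $b(1)=0$, and $\|b'\|_{L^2}^2\le\ell$. So $b\ge\frac34$ on the first of these intervals and $b\le\frac14$ on the second. Thus
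\[
-\int_\Om b'\psi_1^2=\frac{\eps^2\ell^{-8}}2\int_0^1b\chi'\,dx\ge\frac{\eps^2\ell^{-8}}4\ge\frac c\ell\|\psi\|^2 ,
\]
which is \eqref{3.4}.

Corollary \ref{C1} now shows that in each time step, conditionally on the past, the solution fails to be quiet with probability at least $\frac13$. Each such step contributes at least $\ell\tau$ to the time integral of $N+\rho\|w\|^2$. The strong law of large numbers for bounded martingale differences yields
\begin{equation}\label{5.1}
\liminf_{t\to\infty}\frac1t\int_0^t\big(N+\rho\|w\|^2\big)\ge\frac\ell3\qquad\text{almost surely.}
\end{equation}

It remains to use the two energy balances. From \eqref{1.1} and \eqref{1.6},
\[
\frac d{dt}\int_\Om\Big(\frac{T^2}2-(1-x)T\Big)=1+\int_\Om u_1T-N ,
\]
and the integral on the left is bounded. From \eqref{2.1} and \eqref{2.2},
\[
\rho\|w\|^2=\int_\Om(u_1-v_1)T\le\int_\Om u_1T+C .
\]
So the left side of \eqref{5.1} is at most $2\Nu+C$, and the theorem follows for large $\rho$.
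\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} S.~Agmon and L.~Nirenberg, {\it Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. {\bf 20} (1967), 207--229.

\bibitem{ABP} B.~Audoly, H.~Berestycki, and Y.~Pomeau, {\it R\'eaction diffusion en \'ecoulement stationnaire rapide}, C. R. Acad. Sci. Paris S\'er. IIb {\bf 328} (2000), 255--262.

\bibitem{BCR} H.~Berestycki, P.~Constantin, and L.~Ryzhik, {\it Non-planar fronts in Boussinesq reactive flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 23} (2006), 407--437.

\bibitem{Bu} F.~H.~Busse, {\it On Howard's upper bound for heat transport by turbulent convection}, J. Fluid Mech. {\bf 37} (1969), 457--477.

\bibitem{CKOR} P.~Constantin, A.~Kiselev, A.~Oberman, and L.~Ryzhik, {\it Bulk burning rate in passive-reactive diffusion}, Arch. Ration. Mech. Anal. {\bf 154} (2000), 53--91.

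\bibitem{CKR} P.~Constantin, A.~Kiselev, and L.~Ryzhik, {\it Fronts in reactive convection: bounds, stability, and instability}, Comm. Pure Appl. Math. {\bf 56} (2003), 1781--1803.

\bibitem{CLR} P.~Constantin, M.~Lewicka, and L.~Ryzhik, {\it Travelling waves in two-dimensional reactive Boussinesq systems with no-slip boundary conditions}, Nonlinearity {\bf 19} (2006), 2605--2615.

\bibitem{CNR} P.~Constantin, A.~Novikov, and L.~Ryzhik, {\it Relaxation in reactive flows}, Geom. Funct. Anal. {\bf 18} (2008), 1145--1167.

\bibitem{CRRV} P.~Constantin, J.-M.~Roquejoffre, L.~Ryzhik, and N.~Vladimirova, {\it Propagation and quenching in a reactive Burgers--Boussinesq system}, Nonlinearity {\bf 21} (2008), 221--271.

\bibitem{DOR} C.~R.~Doering, F.~Otto, and M.~G.~Reznikoff, {\it Bounds on vertical heat transport for infinite-Prandtl-number Rayleigh--B\'enard convection}, J. Fluid Mech. {\bf 560} (2006), 229--241.

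\bibitem{FP} J.~F\"oldes and J.~H.~Park, {\it A lower bound on the Nusselt number in stochastically forced Rayleigh--B\'enard convection}, preprint, arXiv:2611.32984.

\bibitem{G} G.~P.~Galdi, {\it An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011, Chapters III and IV.

\bibitem{Hi} E.~P.~Hicks, {\it Rayleigh--Taylor unstable flames: thin and thick}, preprint, arXiv:2603.11406.

\bibitem{Ho} L.~N.~Howard, {\it Convection at high Rayleigh number}, in Applied Mechanics (H.~G\"ortler, ed.), Springer, 1966, 1109--1115.

\bibitem{Kh} A.~M.~Khokhlov, {\it Propagation of turbulent flames in supernovae}, Astrophys. J. {\bf 449} (1995), 695--713.

\bibitem{Ki} Y.~Kifer, {\it The exit problem for small random perturbations of dynamical systems with a hyperbolic fixed point}, Israel J. Math. {\bf 40} (1981), 74--96.

\bibitem{KR} A.~Kiselev and L.~Ryzhik, {\it Enhancement of the traveling front speeds in reaction-diffusion equations with advection}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 18} (2001), 309--358.

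\bibitem{L} M.~Lewicka, {\it Existence of traveling waves in the Stokes--Boussinesq system for reactive flows}, J. Differential Equations {\bf 237} (2007), 343--371.

\bibitem{LM} M.~Lewicka and P.~B.~Mucha, {\it On the existence of traveling waves in the 3D Boussinesq system}, Comm. Math. Phys. {\bf 292} (2009), 417--429.

\bibitem{LR} M.~Lewicka and M.~Raoofi, {\it A stability result for the Stokes--Boussinesq equations in infinite 3d channels}, arXiv:1208.4214.

\bibitem{M} W.~V.~R.~Malkus, {\it The heat transport and spectrum of thermal turbulence}, Proc. Roy. Soc. London Ser. A {\bf 225} (1954), 196--212.

\bibitem{NR} A.~Novikov and L.~Ryzhik, {\it Boundary layers and KPP fronts in a cellular flow}, Arch. Ration. Mech. Anal. {\bf 184} (2007), 23--48.

\bibitem{OS} F.~Otto and C.~Seis, {\it Rayleigh--B\'enard convection: improved bounds on the Nusselt number}, J. Math. Phys. {\bf 52} (2011), 083702.

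\bibitem{RZ} L.~Ryzhik and A.~Zlato\v s, {\it KPP pulsating front speed-up by flows}, Commun. Math. Sci. {\bf 5} (2007), 575--593.

\bibitem{TV} R.~Texier-Picard and V.~Volpert, {\it Probl\`emes de r\'eaction-diffusion-convection dans des cylindres non born\'es}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 333} (2001), 1077--1082.

\bibitem{VR} N.~Vladimirova and R.~Rosner, {\it Model flames in the Boussinesq limit: the effects of feedback}, Phys. Rev. E {\bf 67} (2003), 066305.

\bibitem{WDCK} B.~Wen, Z.~Ding, G.~P.~Chini, and R.~R.~Kerswell, {\it Heat transport in Rayleigh--B\'enard convection with linear marginality}, Philos. Trans. Roy. Soc. A {\bf 380} (2022), 20210039.

\bibitem{Z} A.~Zlato\v s, {\it Reaction-diffusion front speed enhancement by flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 28} (2011), 711--726.

\end{thebibliography}

\end{document}
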